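\documentclass[12pt,a4paper]{article}
\usepackage{amssymb, amsmath, amsthm, amsfonts}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\con}[1]{\overset{#1}{\longleftrightarrow}}
\newcommand{\ncon}[1]{\overset{#1}{\nleftrightarrow}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\begin{document}
\begin{center}
{\textsf{\large On Long Range Percolation With Arbitrary Tails}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
Join each pair of sites $x,y\in\Z^d$, $d\geq2$, independently with probability $p_{x-y}$, and assume only that the support of $p$ is not contained in a line. We prove that if there is an infinite cluster, then there is still one after all edges longer than some $N$ are deleted. No hypothesis of decay, regularity, lattice symmetry or supercriticality is needed. As a consequence, the phase transition is continuous for every summable interaction not supported on a line.
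\end{abstract}

\vspace{0.3cm}

A {\it kernel} is a function $p:\Z^d\to[0,1]$ with $p_0=0$ and $p_x=p_{-x}$. On the complete graph with vertex set $\Z^d$, let $P=P^p$ be the product measure under which the edge $\langle x,y\rangle$ is open with probability $p_{x-y}$. Let $\theta(p)=P(0\lr\infty)$ be the probability that the cluster of the origin is infinite. Writing $|x|$ for the supremum norm, we denote by $P_N$ the measure associated with the truncated kernel
\[
p_{N,x}=\begin{cases}p_x&\text{ if }|x|\leq N,\\ 0&\text{ if }|x|>N.\end{cases}
\]
We call $p$ {\it non-degenerate} if its support is not contained in a line through the origin.

The truncation question asks whether $P(0\lr\infty)>0$ forces $P_N(0\lr\infty)>0$ for some $N$. Friedli, de Lima and Sidoravicius \cite{FLS} proved that it does for kernels which have the same values $p_n$ on each coordinate axis and satisfy $\limsup p_n>0$. For non-summable kernels, after the partial results of \cite{SSV,FLS,FL,CL,Ba2} and others, the question was recently settled by Hartarsky, Severo and Teixeira \cite{HST}. For summable kernels, the known answers rest on assumptions about the tail. Strictly above the critical point, Meester and Steif \cite{MS} treated exponential decay, and B\"aumler \cite{Ba1} treated symmetric kernels with $p_x=O(|x|^{-2d})$. Berger \cite{Be} treated $p_x\asymp|x|^{-s}$ with $d<s<2d$; see also \cite{MK}. At the critical point the question includes that of the continuity of the phase transition. Besides \cite{Be}, continuity is known for symmetric kernels with exponential decay on $\Z^2$ \cite{ARPS}, and for kernels constant on a finite support \cite{OA}. The closest result is due to Pei \cite{Pe}, who proved it for kernels that have all the lattice symmetries, are positive on nearest neighbours, and satisfy $\liminf_n n^d\sum_{|x|>n}p_x=0$. This leaves out, for instance, $p_x\asymp|x|^{-2d}$ and slowly decaying lacunary kernels.

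Here we answer the question for all non-degenerate kernels. We rely on the recently proved inequality of Kozma and Nitzan \cite{KN}. Step 3 below adapts their renormalization, which builds on \cite{GM} and was extended to long edges in \cite{Pe}. In Step 5, the idea of replacing symmetry by an extremal choice of parallelogram comes from Martineau and Tassion \cite{MT}. The new ingredient is Step 4, which removes all assumptions on the tail. If a cluster leaves a box by long jumps that are spread over many scales, then its volume grows so fast that at some later stage a single scale suffices.

\begin{theo}\label{T1} $(d\geq2)$ Let $p$ be non-degenerate, with $\theta(p)>0$. Then there is a finitely supported kernel $q$ such that $\theta(q)>0$ and $q_x<p_x$ whenever $q_x>0$. In particular,
\[
P_N(0\lr\infty)>0\quad\text{for all large }N.
\]
\end{theo}

\begin{theo}\label{T2} $(d\geq2)$ Let $p$ be non-degenerate.

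\noindent{\rm(a)} If $p^k\to p$ pointwise, then $\liminf_k\theta(p^k)\geq\theta(p)$. In particular, $P_N(0\lr\infty)\to P(0\lr\infty)$.

\noindent{\rm(b)} If $\sum_x|p^k_x-p_x|\to0$, then $\theta(p^k)\to\theta(p)$.

\noindent{\rm(c)} Let $J\geq0$ be even, summable and not supported on a line, with $J_0=0$. Then $\beta\mapsto\theta(1-e^{-\beta J})$ is continuous and vanishes at the critical point $\beta_c(J)$. The critical points of the truncations of $J$ converge to $\beta_c(J)$.
\end{theo}

Apart from textbook facts \cite{Gr}, we use two results. First, if the support of $p$ generates $\Z^d$, then there is almost surely at most one infinite cluster \cite{AKN,GKN}. Second, for independent bond percolation on a finite graph with arbitrary edge probabilities, vertices $o,t$ and a nonempty set of vertices $A$,
\[
P(o\lr t)\geq P(o\lr A)\min_{a\in A}P(a\lr t).
\]
This is Conjecture 1 of \cite{KN}. It was first proved by AI systems; see \cite[Theorem 1]{Go} and \cite{BR,Jo} for proofs and for the history. Join two extra vertices to sets $O$ and $T$ by edges of probability one, and exhaust first the graph and then $A$ by finite sets. This gives, for every product measure on a countable graph,
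\begin{equation}\label{KN}
P(O\lr T)\geq P(O\lr A)\inf_{a\in A}P(a\lr T).
\end{equation}

\head{Proof of Theorem \ref{T1}.} An edge or a path is {\it inside} $D$ if all its vertices are in $D$. Let $K(D)$ be the set of vertices joined to $0$ by an open path inside $D$, and put $p(E)=\sum_{z\in E}p_z$. We use Chebyshev's inequality in the following form: a sum of independent Bernoulli variables with mean at least $\lambda$ is less than $\lambda/2$ with probability at most $4/\lambda$.

\head{Step 1: branching, and reduction to summable kernels.}

\begin{lem}\label{branch}
Let $p$ be any kernel. Let $D,D'\ni0$ and $E_1,\dots,E_k$ be such that the sets $D$ and $D+E_j+D'$, $1\leq j\leq k$, are pairwise disjoint. Let ${\cal A}$ be an event depending on the edges inside $D'$. Call $j$ fertile if there is an open edge $\langle x,x+z\rangle$, with $x\in K(D)$ and $z\in E_j$, such that the translate of ${\cal A}$ by $x+z$ occurs. Suppose that $M\geq1$, that $Vp(E_j)\leq M$ for all $j$, and that
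\[
0<\lambda\leq \frac{P({\cal A})\,V}{2M}\sum_jp(E_j).
\]
Then $P(|K(D)|\geq V\text{ and fewer than }\lambda/2\text{ indices are fertile})\leq4/\lambda$.
\end{lem}

\noindent{\bf Proof.} Condition on the edges inside $D$, with $|K(D)|\geq V$. The fertility of different indices then depends on disjoint sets of edges. Consider the first open edge $\langle x,x+z\rangle$ as above, in a fixed enumeration. This shows that $j$ is fertile with probability at least $P({\cal A})(1-e^{-Vp(E_j)})\geq P({\cal A})Vp(E_j)/(2M)$. Now apply Chebyshev's inequality. \qed

\medskip
Suppose that $p_x=1$ for some $x$. Take $y$ in the support, linearly independent of $x$, and put $q_{\pm x}=1-p_y/4$ and $q_{\pm y}=p_y/2$. This is an anisotropic square lattice with $q_x+q_y>1$, which percolates \cite[Section 11.9]{Gr}. So we may assume that $p_x<1$ for all $x$.

Suppose next that $\sum p_x=\infty$. This case follows from \cite{HST}, but a direct reduction is short. We construct finitely supported kernels $0=p^0\leq p^1\leq\dots\leq p$ and centred cubes $D_i$ such that
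\[
P^{p^i}(|K(D_i)|\geq V_i)\geq\tfrac12+2^{-i-1},
\]
where $D_0=\{0\}$, $V_0=1$, $\lambda_i=2^{i+4}$ and $V_{i+1}=\lambda_iV_i/2$. The sum of $\min(p_z,1/V_i)$ diverges on some coset of any lattice $m\Z^d$. We can therefore pick finitely many $z_j$ outside the support of $p^i$ such that $D_i$ and the sets $z_j+D_i+D_i$ are pairwise disjoint and
\[
4\lambda_i\leq V_i\sum_j\min(p_{z_j},1/V_i)\leq4\lambda_i+1.
\]
Obtain $p^{i+1}$ from $p^i$ by putting the value $\min(p_{z_j},1/V_i)$ at $\pm z_j$, and let $D_{i+1}$ contain all these sets. Apply Lemma \ref{branch} to $p^{i+1}$ with $D=D'=D_i$, $E_j=\{z_j\}$, $M=1$, $\lambda=\lambda_i$ and ${\cal A}=\{|K(D_i)|\geq V_i\}$. Each fertile index contributes $V_i$ vertices, so the bound holds for $i+1$. Since $V_i\geq8^i$, the kernel $\sup_ip^i$ is summable, and it percolates. After raising it to $p$ at two independent vectors and their opposites, we have a summable non-degenerate percolating kernel below $p$. It suffices to prove the theorem for that kernel.

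Finally, the support generates a group isomorphic to some $\Z^{d'}$ with $d'\geq2$, and we work in this group. From now on,
\[
\max_xp_x<1,\quad\sum_xp_x<\infty,\quad\text{the support generates }\Z^d,\quad\theta:=\theta(p)>0.
\]

\head{Step 2: typical connections.} Fix a finite symmetric generating subset $G$ of the support. Call $\langle x,y\rangle$ a {\it $G$-edge} if $x-y\in G$, and let $\Lambda_r$ be the set of sums of at most $r$ elements of $G$. An infinite cluster exists almost surely, so $\zeta_r:=P(\Lambda_r\nlr\infty)\to0$. The {\it defect} of an event ${\cal A}$ is
\[
\Delta({\cal A})=P(\{0\lr\infty\}\setminus{\cal A}).
\]
A sequence of events is {\it typical} if its defects tend to $0$.

For a set $H$ of oriented edges, $A\con{H}T$ means that some open path from $A$ to $T$ makes all its steps in $H$. When $H$ is replaced by a set of vertices $D$, we allow the steps that start in $D$. Thus only the last vertex of the path may lie outside $D$. A sequence $(H_n,T_n)$ is {\it admissible} if each oriented edge is eventually in $H_n$ and each vertex is eventually outside $T_n$.

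\begin{lem}\label{typ}
Let $(H_n,T_n)$ be admissible, and put $a_r=\limsup_nP(\Lambda_r\ncon{H_n}T_n)$.

\noindent{\rm(i)} If $a_r\to0$, then $0\con{H_n}T_n$ is typical. If $0\con{H_n}T_n$ is typical, then $a_r\leq\zeta_r$ for all $r$.

\noindent{\rm(ii)} If $(H_n,T_n')$ is also admissible and $0\con{H_n}T_n\cup T_n'$ is typical, then
\[
\min\{\Delta(0\con{H_n}T_n),\,\Delta(0\con{H_n}T_n')\}\to0.
\]
\end{lem}

\noindent{\bf Proof.} (i) Fix $r$. Almost surely, for all large $n$, the finite clusters that meet $\Lambda_r$ miss $T_n$. By uniqueness, the remaining vertices of $\Lambda_r$ are joined to each other in $H_n$ for all large $n$. Hence $\limsup_n\Delta(0\con{H_n}T_n)\leq a_r$.

Conversely, the event $\{\Lambda_r\lr\infty,\ \Lambda_r\ncon{H_n}T_n\}$ is independent of the edges inside $\Lambda_r$. If it occurs and all $G$-edges inside $\Lambda_r$ are open, then $0\lr\infty$ and $0\ncon{H_n}T_n$. So its probability tends to $0$ when $0\con{H_n}T_n$ is typical.

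(ii) Otherwise both defects stay away from $0$ along a subsequence. Along a further subsequence, the upper limits $a_r$ and $a_r'$ associated with $T_n$ and $T_n'$ are limits for all $r$. By (i) and the Harris inequality, $a_ra_r'\leq\zeta_r$. Both sequences are nonincreasing in $r$, so one of them tends to $0$. This contradicts (i). \qed

\medskip
A {\it scaling} is a sequence of linear maps $\phi_n=(f_n,g_n):\Z^d\to\R^2$ tending to $0$. Given a scaling, a set $U\subset\R^2$ also stands for the set of vertices $\phi_n^{-1}(U)$. Let $B(R)=[-R,R]^2$. A vector $u\in\R^2\setminus\{0\}$ is {\it reachable} if there is an $R$ such that
\[
0\con{B(R)}u+B(\delta)\quad\text{is typical for every }0<\delta<|u|.
\]
This notion is preserved by invertible linear maps of $\R^2$. Since $p_x=p_{-x}$, the vector $-u$ is reachable whenever $u$ is.

We pass to subsequences freely. Repeated subdivision, Lemma \ref{typ}(ii) and a diagonal extraction give the following fact.
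\begin{equation}\label{compact}
\begin{array}{c}
\text{If $Q\subset\R^2\setminus\{0\}$ is compact and $0\con{B(R)}Q$ is typical,}\\
\text{then along a subsequence some $u\in Q$ is reachable.}
\end{array}
\end{equation}

\head{Step 3: a finite size criterion.} We first show how to glue connections.

\begin{lem}\label{glue}
For $r\geq1$ and $0<\epsilon<1$ there is $C=C(p,r,\epsilon)\geq1$ with the following property. Let $P'$ be a product measure on the edges, let $O,A,T\subset\Z^d$, and suppose that $Z=A+\Lambda_r$ is disjoint from $O$. Assume that under $P'$ each edge $\langle x,y\rangle$ meeting $Z$ has probability at most $p_{x-y}$, and each $G$-edge inside $Z$ has probability at least $p_{x-y}/2$. If $P'(a+\Lambda_r\nlr T)\leq\epsilon^2$ for all $a\in A$, then
\[
P'(O\nlr T)\leq5\epsilon+C\,P'(O\nlr A).
\]
\end{lem}

\noindent{\bf Proof.} Call $a\in A$ a {\it seed} if all $G$-edges inside $a+\Lambda_r$ are open. This has probability at least some $s=s(p,r)>0$. Put $m=\lceil4/(s\epsilon)\rceil$ and $m'=m|\Lambda_{4r}|$.

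Let $W$ be the set of vertices joined to $O$ outside $Z$, and let $Y$ be the set of vertices of $Z$ having an open edge to $W$. Given $W$, the events $\{y\in Y\}$ are independent. Each has probability at most $1-\kappa$, where $\kappa=\prod_x(1-p_x)>0$. Let $\mu=E'(|Y|\mid W)$ and $\mu_0=\max(2m',4/\epsilon)$. If $\mu\geq\mu_0$, then $P'(|Y|<m'\mid W)\leq\epsilon$. If $\mu<\mu_0$, then $P'(Y=\emptyset\mid W)\geq e^{-\mu_0/\kappa}$. With $C=e^{\mu_0/\kappa}$ we get
\begin{equation}\label{entr}
P'(|Y|<m')\leq\epsilon+C\,P'(Y=\emptyset)\leq\epsilon+C\,P'(O\nlr A).
\end{equation}

Let ${\cal F}$ be generated by the edges inside $Z$. It is independent of $Y$. Call a seed $a$ {\it bad} if $P'(a\nlr T\mid{\cal F})>\epsilon$, and let $A^*$ be the set of the other seeds. By the Markov and Harris inequalities,
\[
\epsilon\,P'(a\text{ is a bad seed})\leq P'(a\text{ is a seed},\ a+\Lambda_r\nlr T)\leq\epsilon^2P'(a\text{ is a seed}).
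\]
Condition on $Y$, with $|Y|\geq m'$. Choose greedily $a_1,\dots,a_m\in A$ such that the sets $a_i+\Lambda_r$ are disjoint and each meets $Y$. Let $\nu\geq ms$ be the expected number of seeds among the $a_i$. There are fewer than $\nu/2$ seeds with probability at most $\epsilon$, and there are at least $\nu/2$ bad seeds with probability at most $2\epsilon$. Outside these two events, $O\lr A^*$. Together with \eqref{entr}, this gives $P'(O\nlr A^*)\leq4\epsilon+CP'(O\nlr A)$.

Finally, $P'(\,\cdot\mid{\cal F})$ is a product measure and $A^*$ is ${\cal F}$-measurable. So \eqref{KN} gives $P'(O\nlr T)\leq\epsilon+P'(O\nlr A^*)$. \qed

\begin{prop}\label{crit}
If some scaling has two linearly independent reachable vectors, then the conclusion of Theorem \ref{T1} holds.
\end{prop}

\noindent{\bf Proof.} We may assume that $(\pm1,0)$ and $(0,\pm1)$ are reachable with a common integer $R\geq2$. Put $\rho=2R$. Call a vector $z$, and any edge $\langle x,x+z\rangle$, {\it short} if $|\phi_n(z)|\leq\rho$.

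\smallskip
{\it Following a path.} Let $\gamma$ be a self-avoiding nearest neighbour path in $\Z^2$ from $0$ to $v\neq0$. Let $H_n(\gamma)$ be the set of short edges inside $\gamma+B(\rho)$, with both orientations. We claim that
\begin{equation}\label{path}
0\con{H_n(\gamma)}v+B(\delta)\quad\text{is typical for every }0<\delta\leq\tfrac12.
\end{equation}
For paths of length one this is the hypothesis. For a longer path, let $v'$ be the vertex before $v$. Fix $\epsilon$, and then $r$ with $\zeta_r<\epsilon^2$. Let $P'$ be $P$ with all edges outside $H_n(\gamma)$ closed, and take
\[
O=\Lambda_s,\qquad A=v'+B(\delta/2),\qquad T=v+B(\delta).
\]
Since $v-v'$ is reachable, Lemma \ref{typ}(i) and translation invariance show that the hypotheses of Lemma \ref{glue} hold for large $n$. By induction on the length, $\limsup_nP'(\Lambda_s\nlr T)\leq5\epsilon+C\zeta_s$. Let $s\to\infty$ and then $\epsilon\to0$. Lemma \ref{typ}(i) now gives \eqref{path}.

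\smallskip
{\it Choice of $q$.} Fix $\epsilon>0$ such that oriented site percolation on $\Z_+^2$ with parameter $1-14\epsilon$ percolates. Take $r$ with $\zeta_r<\epsilon^2$, and $C$ from Lemma \ref{glue}. Put $\delta=\epsilon/C$, and take $k$ with $(1-\delta)^k\leq\epsilon$. Let $t_j=10\rho j$ and $L=t_{k+3}$.

By \eqref{path} and Lemma \ref{typ}(i), we can fix $n$ such that $\phi_n(\Lambda_r)\subset B(\frac12)$ and, for all the finitely many $\gamma$ of length at most $3L$,
\begin{equation}\label{fsc}
P\big(\Lambda_r\con{H_n(\gamma)}v+B(\tfrac12)\big)>1-\epsilon^2.
\end{equation}
Let $q_z=(1-1/m)p_z$ for short $z$ with $|z|\leq m$, and $q_z=0$ otherwise. By monotone convergence, if $m$ is large then \eqref{fsc} also holds under $P^q$, and $q\geq p/2$ on $G$. From now on we work under $P^q$, so all open edges are short. We show that $\theta(q)>0$.

\smallskip
{\it The exploration.} For an oriented bond $b=(v,w)$ of $\Z_+^2$, with $w-v\in\{(1,0),(0,1)\}$, put $t_b(\xi)=(\xi-Lv)\cdot(w-v)$ and
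\begin{align*}
N_b&=[Lv,Lw]+B(2\rho),& N_{b,j}&=N_b\cap\{t_b\leq t_j\},\\
N_b^+&=[Lv,Lw]+B(5\rho),& A_{b,j}&=N_b\cap\{t_j-\rho\leq t_b\leq t_j\}.
\end{align*}
We go through the sites $w\in\Z_+^2$ in order of increasing $w_1+w_2$. We maintain a region $X\subset\R^2$, initially empty, and the revealed edges are exactly those inside $X$. The origin is examined first. Another site $w$ is examined if there is a bond $b=(v,w)$ with $v$ good, and in that case we choose one such $b$. This bond received a level $j(b)\in\{1,\dots,k\}$ when $v$ was examined. To examine $w$, put
\[
X'=X\cup\big(N_b^+\cap\{t_b>t_{j(b)}\}\big),\qquad\text{or }X'=B(5\rho)\text{ if }w=0.
\]
For each of the two bonds $c$ starting at $w$, and for $1\leq i\leq k$, define
\[
{\cal E}_{c,i}=\{\Lambda_r\lr A_{c,i+1}\text{ inside }X'\cup N_{c,i+1}\}.
\]
Let $\pi_{c,i}$ be the conditional probability of ${\cal E}_{c,i}$ given the edges inside $X'\cup N_{c,i}$. Let $j(c)$ be the first $i$ with $\pi_{c,i}\geq1-\delta$, or $k$ if there is none. The site $w$ is {\it good} if such an $i$ exists for both bonds. The new region $X$ is the union of $X'$ and the two sets $N_{c,j(c)}$.

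Each level $j(c)$ is determined by the revealed edges, and no short edge joins the two sets $N_c\setminus X'$. So, given the history, the unrevealed edges keep their original law.

Two distinct tubes $N^+$ meet only within distance $5\rho$ of a common endpoint, and all levels lie in $[10\rho,L-30\rho]$. Moreover, when $w$ is about to be examined, neither $w$ nor its successors have been examined. Hence at that moment
\begin{equation}\label{fresh}
X\text{ is disjoint from }N_b^+\cap\{t_b>t_{j(b)}\}\text{ and from both tubes }N_c^+.
\end{equation}
In particular, $X'\cap N_c^+\subset Lw+B(5\rho)$.

\smallskip
{\it Sites are likely to be good.} Fix the history before $w$ is examined, and a bond $c=(w,w')$. Let $P'$ be the conditional measure, with all edges not inside $X'\cup N_c$ closed. Put $T=Lw'+B(1)$. We claim that
\begin{equation}\label{six}
P'(\Lambda_r\nlr T)\leq6\epsilon.
\end{equation}
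For $w=0$ this follows from \eqref{fsc}. Otherwise we apply Lemma \ref{glue} with $O=\Lambda_r$ and $A=A_{b,j(b)+1}$.

By \eqref{fresh}, no further edge relevant to ${\cal E}_{b,j(b)}$ has been revealed since $v$ was examined. Therefore $P'(\Lambda_r\nlr A)\leq\delta$. The set $A+\Lambda_r$ lies in $X'\setminus X$, so the conditions on edge probabilities hold. For $a\in A$, choose $\gamma$ so that $\phi_n(a)+\gamma$ first moves perpendicularly to within $\frac12$ of the axis of $b$, then along $b$ to within $\frac12$ of $Lw$, and then along $c$ to within $\frac12$ of $Lw'$. This path has length at most $3L$. Its $\rho$-neighbourhood lies in $(N_b^+\cap\{t_b>t_{j(b)}\})\cup N_c$, which is unexplored by \eqref{fresh}. So \eqref{fsc} gives $P'(a+\Lambda_r\nlr T)\leq\epsilon^2$. Lemma \ref{glue} now yields \eqref{six}, since $C\delta=\epsilon$.

Consider an open path from $\Lambda_r$ to $T$ inside $X'\cup N_c$. The vertex preceding its first visit to $N_c\cap\{t_c>t_{i+1}\}$ lies in $N_c^+$ but not in $X'$, and therefore lies in $A_{c,i+1}$. So the existence of such a path implies all the events ${\cal E}_{c,i}$. Both ${\cal E}_{c,i}$ and $\pi_{c,i}$ are determined by the edges inside $X'\cup N_{c,i+1}$. By successive conditioning, the probability that ${\cal E}_{c,i}$ occurs and $\pi_{c,i}<1-\delta$ for every $i\leq k$ is at most $(1-\delta)^k\leq\epsilon$. Hence $w$ is good with conditional probability at least $1-2(6\epsilon+\epsilon)$.

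By the choice of $\epsilon$, there are infinitely many good sites with positive probability. If $w$ is good then $\pi_{c,j(c)}>0$, so the revealed edges join $\Lambda_r$ to a vertex within distance $\rho$ of $N_c$. Thus $\Lambda_r\lr\infty$ with positive probability, and $\theta(q)>0$. \qed

\head{Step 4: long jumps.} A cluster that leaves a box may overshoot it by an arbitrary amount. We show that it nevertheless produces a reachable vector at some scale, and that a second direction is not lost on the way.

\begin{prop}\label{jump}
Let $(f_n,g_n)$ be a scaling for which
\[
0\con{B(1)}\{|f_n|>1,\ |g_n|\leq1\}
\]
is typical. Then, along a subsequence, there are $s_n,s_n'\geq1$ such that the scaling $(f_n/s_n,g_n/s_n')$ has a reachable vector with nonzero first coordinate. If in addition some vector $(0,u_2)$ is reachable for $(f_n,g_n)$, then the new scaling can be chosen to have two linearly independent reachable vectors.
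\end{prop}

\noindent{\bf Proof.} We drop the index $n$. Under the additional hypothesis, fix $R\geq1$ and $0<\sigma\leq1$ such that
\begin{equation}\label{vert}
0\con{B(R)}B(R)\cap\{g\geq\sigma\}\quad\text{is typical.}
\end{equation}
Without that hypothesis, put $R=\sigma=1$. Let $k_0=\lceil3/\sigma\rceil$, and fix a power of two $C=2^c\geq20k_0R$.

Split the target into its parts $|f|\leq C+1$ and $|f|>C+1$. By Lemma \ref{typ}(ii), along a subsequence the connection to one of them is typical. If it is the first part, \eqref{compact} gives a reachable vector with nonzero first coordinate, and we take $s_n=s_n'=1$. So assume that it is the second part, and call this event the {\it far exit}.

\smallskip
{\it The cluster is large.} For $l\geq c$ put
\[
E_l=\{z:2^l<f(z)\leq2^{l+1},\ |g(z)|\leq2\},\qquad w_l=p(E_l).
\]
Write $w(I)=\sum_{l\in I}w_l$, $w=\sum_{l\geq c}w_l$ and $K=K(B(1))$. Given $K$, the far exit fails with probability at least $e^{-\chi|K|w}$, where $\chi=2/(1-\max p)$. So, for fixed $m$ and $M$,
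\[
e^{-\chi M}P(|K|\geq m,\ |K|w\leq M)\leq P(m\leq|K(\Z^d)|<\infty)+o(1).
\]
The event $\{|K|\geq m\}$ is typical. Letting $m\to\infty$, we see that $\{|K|w>M\}$ is typical for each fixed $M$. We can therefore choose $M=M_n\to\infty$ such that $\{|K|\geq V_0\}$ is typical, where $V_0=3M^2/w$. Fix a finite set $I_0$ of indices $l\geq c$, all of the same parity, with $w(I_0)\geq w/3$.

\smallskip
{\it Growth.} Let $n$ be large, and put $\eta=\theta/72$ and $a_0=1$. We define recursively numbers $a_i\geq2^i$ and $V_i$, and sets $I_i\subset I_0$. With
\[
D_i=\{|f|\leq a_i,\ |g|\leq3\cdot2^i-2\},\qquad N_i=V_i\,w(I_i)/M,
\]
and $\Delta_i=\Delta(|K(D_i)|\geq V_i)$, they will satisfy
\begin{equation}\label{ind}
2^l\geq Ca_i\ \ (l\in I_i),\qquad\eta N_i\geq(\eta M)^{2^i},\qquad\Delta_i\leq\Delta_0+\sum_{j<i}(\eta M)^{-2^j}.
\end{equation}
These hold for $i=0$. The last bound shows that $\Delta_i\to0$ uniformly in $i$ as $n\to\infty$. In particular, $P(|K(D_i)|\geq V_i)\geq\theta/2$.

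We stop at stage $i$ if $V_iw_l\geq M$ for some $l\in I_i$. Otherwise, let $I_i^-$ be the shortest initial segment of $I_i$ with $w(I_i^-)\geq w(I_i)/3$, and let $l^*$ be its largest element. Put
\[
a_{i+1}=2^{l^*+2},\qquad I_{i+1}=\{l\in I_i:l\geq l^*+2+c\},\qquad V_{i+1}=\theta N_iV_i/24.
\]
Each $w_l$ with $l\in I_i$ is less than $w(I_i)/N_i$, and $N_i\geq M\geq3(c+2)$. Hence $w(I_{i+1})\geq w(I_i)/3$, and so $N_{i+1}\geq\eta N_i^2$. This gives the first two assertions of \eqref{ind} for $i+1$.

For the third, note that if $|f|\leq Ca_i/10$ on $D'$, then
\begin{equation}\label{sep}
D_i+E_l+D'\subset\{\tfrac34\,2^l<f\leq\tfrac94\,2^l\}\qquad(l\in I_i).
\end{equation}
Since the indices have the same parity, these sets are disjoint from each other. They are also disjoint from $D_i$. When $D'=D_i$ and $l\in I_i^-$, they lie in $D_{i+1}$. Apply Lemma \ref{branch} with $D=D'=D_i$, the sets $E_l$ for $l\in I_i^-$, ${\cal A}=\{|K(D_i)|\geq V_i\}$ and $\lambda=\theta N_i/12$. We obtain
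\[
P\big(|K(D_i)|\geq V_i,\ |K(D_{i+1})|<V_{i+1}\big)\leq\frac{48}{\theta N_i}\leq(\eta M)^{-2^i},
\]
which completes the induction.

\smallskip
{\it The first direction.} The sets $I_i$ are finite, nonempty and strictly decreasing. So the construction stops at some stage $h$, with an index $\ell\in I_h$ such that $V_hw_\ell\geq M$. The new scaling is $(f/2^\ell,g/2^h)$.

With defect at most $\Delta_h+e^{-M}$, there is an open edge $\langle x,x+z\rangle$ with $x\in K(D_h)$ and $z\in E_\ell$. Since $a_h\leq2^\ell/C$, in the new scaling
\[
0\con{B(3)}Q_1:=[\tfrac12,3]\times[-3,3]\quad\text{is typical.}
\]
By \eqref{compact}, this proves the first assertion.

\smallskip
{\it The second direction.} Assume \eqref{vert}. We claim that, in the new scaling,
\begin{equation}\label{second}
0\con{B(C)}Q_2:=[-R/C,R/C]\times[\sigma,C]\quad\text{is typical.}
\end{equation}
For those $n$ with $h=0$, this follows from \eqref{vert}, because $2^\ell\geq C$. Suppose that $h=i+1\geq1$, and put $k=k_02^h$. In the old scaling, let
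\[
A_j=B(jR)\cap\{g\geq j\sigma\},\qquad D'=B(kR),\qquad{\cal A}=\{0\lr A_k\text{ inside }D'\}.
\]
By \eqref{vert}, for $j<k$ each vertex of $A_j$ is joined to $A_{j+1}$ inside $D'$ with probability at least $\theta/2$. Repeated use of \eqref{KN} gives $P({\cal A})\geq(\theta/2)^k$.

We have $kR\leq2k_0Ra_i\leq Ca_i/10$, so \eqref{sep} applies. By \eqref{ind}, we may use Lemma \ref{branch} with $D=D_i$, the sets $E_l$ for $l\in I_i^-$, and
\[
\lambda=\big(\eta M(\theta/2)^{2k_0}\big)^{2^i}\leq(\theta/2)^kN_i/6.
\]
This $\lambda$ tends to infinity with $n$, uniformly in $i$. So, with defect at most $\Delta_i+4/\lambda\to0$, some index is fertile. The origin is then joined to a vertex at which $g\geq k\sigma-3\cdot2^i\geq2^h$. Along the connecting path,
\[
|f|\leq a_h\leq2^\ell/C,\qquad|g|\leq3\cdot2^i+kR\leq C2^h.
\]
This proves \eqref{second}.

By \eqref{compact}, along a subsequence there are reachable vectors $u\in Q_1$ and $v\in Q_2$. They are independent, since $u_1v_2-u_2v_1\geq\sigma/2-3R/C>0$. \qed

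\head{Step 5: finding two directions.} Let $e_1,\dots,e_d$ be the standard basis. By Poincar\'e recurrence and uniqueness, almost surely on $\{0\lr\infty\}$,
\begin{equation}\label{axes}
\text{for each $j$, the cluster of $0$ contains $ke_j$ for infinitely many }k\geq1.
\end{equation}
So Proposition \ref{jump} applies to the scaling $x\mapsto(x_2/n,0)$. After a rescaling by a constant, it provides $\sigma>0$ and linear forms $g_n\to0$, multiples of $x_2$, such that $0\con{S_n}T_n$ is typical, where
\[
S_n=\{|g_n|\leq1\},\qquad T_n=\{\sigma\leq|g_n|\leq1\}.
\]
For a linear form $f$, put $\|f\|=\max_j|f(e_j)|$ and $D=S_n\cap\{|f|\leq1\}$. Define the defects of crossing $D$ and of leaving it sideways by
\[
\Delta_n^{\rm cross}(f)=\Delta(0\con{D}T_n\cap D),\qquad\Delta_n^{\rm side}(f)=\Delta(0\con{D}S_n\setminus D).
\]

Fix $\tau>0$. By \eqref{axes}, it is typical that for every $j$ the set $K(S_n)$ contains a point $k_je_j$ with $k_j>1/\tau$. If $\|f\|\geq\tau$, one of these points lies outside $D$. Hence we can choose positive $\tau_n\to0$ so slowly that the first of the three quantities
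\[
\sup_{\|f\|\geq\tau_n}\Delta_n^{\rm side}(f),\qquad\sup_{\|f\|\leq\tau_n}\min\{\Delta_n^{\rm cross}(f),\Delta_n^{\rm side}(f)\},\qquad\Delta_n^{\rm cross}(0)
\]
tends to $0$. The third tends to $0$ by the choice of $g_n$. A path from $0$ to $T_n$ in $S_n$ either stays in $D$ or leaves it sideways. So the second also tends to $0$, by Lemma \ref{typ}(ii) applied to an arbitrary sequence of forms with $\|f_n\|\leq\tau_n$.

Let $\epsilon_n\to0$ be strictly larger than all three quantities, and put
\[
{\cal L}_n=\{f:\|f\|\leq\tau_n,\ \Delta_n^{\rm cross}(f)\leq\epsilon_n\},\qquad m_n=\sup_{f\in{\cal L}_n}f(e_1).
\]
Every $f\notin{\cal L}_n$ satisfies $\Delta_n^{\rm side}(f)\leq\epsilon_n$. Also $0<m_n<\infty$, because $\Delta_n^{\rm cross}(tx_1)\to\Delta_n^{\rm cross}(0)<\epsilon_n$ as $t\downarrow0$.

Pick $f_n\in{\cal L}_n$ with $f_n(e_1)>m_n/2$. By \eqref{compact}, along a subsequence the scaling $(f_n,g_n)$ has a reachable vector $u$ with $u_2\neq0$. Define
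\[
f_n'=2\Big(f_n-\frac{u_1}{u_2}\,g_n\Big).
\]
Then $(0,u_2)$ is reachable for the scaling $(f_n',g_n)$. Since $g_n(e_1)=0$, we have $f_n'(e_1)>m_n$. Thus $f_n'\notin{\cal L}_n$, and $\Delta_n^{\rm side}(f_n')\to0$. So $(f_n',g_n)$ satisfies both hypotheses of Proposition \ref{jump}. We obtain a scaling with two linearly independent reachable vectors, and Proposition \ref{crit} completes the proof of Theorem \ref{T1}. \qed

\head{Proof of Theorem \ref{T2}.} Couple all kernels by independent uniform variables, with $\langle x,y\rangle$ being $p$-open when $U_{\langle x,y\rangle}<p_{x-y}$.

(a) We may assume that $\theta(p)>0$. Take $q$ from Theorem \ref{T1}, so that $p^k\geq q$ for large $k$. Almost surely, the group generated by the support of $p$ contains an infinite $q$-cluster. If the $p$-cluster of $0$ is infinite, then by uniqueness a finite $p$-open path joins $0$ to that $q$-cluster. This path is $p^k$-open for all large $k$. Fatou's lemma gives the claim.

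(b) Whether the cluster of $0$ has at least $m$ vertices is decided by revealing, one vertex at a time, the edges at no more than $m$ vertices. Hence
\[
\theta(p^k)\leq P^p(|K(\Z^d)|\geq m)+m\sum_x|p_x^k-p_x|.
\]
Let $k\to\infty$ and then $m\to\infty$, and combine the result with (a).

(c) Continuity follows from (b). Since $J$ is summable, $\beta_c(J)>0$, and so continuity forces $\theta=0$ at $\beta_c(J)$. The last assertion follows from Theorem \ref{T1} and monotonicity. \qed

\medskip
\noindent{\bf Remark.} Non-degeneracy cannot be dropped. If $p<1$ is supported on a line, then no truncation percolates. Yet $p$ itself may percolate \cite{NS}, and its phase transition may be discontinuous \cite{AN}. Our proof uses compactness and gives no bound on $N$.

\begin{thebibliography}{ARPS}
\small
\bibitem[AKN]{AKN} M. Aizenman, H. Kesten, C.M. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, {\it Comm. Math. Phys.} 111 (1987).
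\bibitem[AN]{AN} M. Aizenman, C.M. Newman, Discontinuity of the percolation density in one-dimensional $1/|x-y|^2$ percolation models, {\it Comm. Math. Phys.} 107 (1986).
\bibitem[ARPS]{ARPS} O. Angel, D. de la Riva, C. Panagiotis, Y. Shi, Continuity of the phase transition for long-range Bernoulli percolation with exponential decay on $\Z^2$, arXiv:2610.35233.
\bibitem[Ba1]{Ba1} J. B\"aumler, Continuity of the critical value and a shape theorem for long-range percolation, arXiv:2312.04099.
\bibitem[Ba2]{Ba2} J. B\"aumler, Truncation of long-range percolation with non-summable interactions in dimensions $d\geq3$, arXiv:2410.00303.
\bibitem[Be]{Be} N. Berger, Transience, recurrence and critical behavior for long-range percolation, {\it Comm. Math. Phys.} 226 (2002).
\bibitem[BR]{BR} A. Blanc-Renaudie, Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$, arXiv:2610.10502.
\bibitem[CL]{CL} A.M. Campos, B.N.B. de Lima, Truncation of long-range percolation models with square non-summable interactions, arXiv:2009.13671.
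\bibitem[FL]{FL} S. Friedli, B.N.B. de Lima, On the truncation of systems with non-summable interactions, {\it J. Stat. Phys.} 122 (2006).
\bibitem[FLS]{FLS} S. Friedli, B.N.B. de Lima, V. Sidoravicius, On long range percolation with heavy tails, {\it Electron. Comm. Probab.} 9 (2004).
\bibitem[GKN]{GKN} A. Gandolfi, M.S. Keane, C.M. Newman, Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses, {\it Probab. Theory Related Fields} 92 (1992).
\bibitem[Go]{Go} J.-B. Gou\'er\'e, On the proof of the Kozma--Nitzan conjecture, arXiv:2610.30063.
\bibitem[Gr]{Gr} G. Grimmett, {\it Percolation}, 2nd ed., Springer, 1999.
\bibitem[GM]{GM} G. Grimmett, J. Marstrand, The supercritical phase of percolation is well behaved, {\it Proc. Roy. Soc. London A} 430 (1990).
\bibitem[HST]{HST} I. Hartarsky, F. Severo, A. Teixeira, Weighted isoperimetry implies percolation, arXiv:2609.07768.
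\bibitem[Jo]{Jo} J. Jorritsma, Exploration-based proof of the Kozma--Nitzan inequality, arXiv:2612.12949.
\bibitem[KN]{KN} G. Kozma, S. Nitzan, A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality, arXiv:2401.12397.
\bibitem[MT]{MT} S. Martineau, V. Tassion, Locality of percolation for abelian Cayley graphs, {\it Ann. Probab.} 45 (2017).
\bibitem[MS]{MS} R. Meester, J. Steif, On the continuity of the critical value for long range percolation in the exponential case, {\it Comm. Math. Phys.} 180 (1996).
\bibitem[MK]{MK} Y. Moreno Alonso, J. Komj\'athy, From local giants to locality in long-range percolation, arXiv:2607.18011.
\bibitem[NS]{NS} C.M. Newman, L.S. Schulman, One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\leq2$, {\it Comm. Math. Phys.} 104 (1986).
\bibitem[OA]{OA} OpenAI, No percolation at criticality on quasi-transitive graphs, preprint, github.com/openai/math (2026).
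\bibitem[Pe]{Pe} Y.R. Pei, No infinite cluster at criticality for long-range percolation with fast-decaying interactions, arXiv:2611.01490.
\bibitem[SSV]{SSV} V. Sidoravicius, D. Surgailis, M.E. Vares, On the truncated anisotropic long-range percolation on $\Z^2$, {\it Stochastic Process. Appl.} 81 (1999).
\end{thebibliography}
\end{document}
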